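\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathfrak w}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ha}{\mathscr H}
\DeclareMathOperator{\NM}{NM}
\DeclareMathOperator{\ad}{ad}
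\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[A sharp quantitative cone property]{A sharp quantitative cone property for finite-perimeter sets in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Don, Le Donne, Moisala and Vittone covered the reduced boundary of a finite-perimeter set in a Carnot group by countably many sets with a cone property, and Verzellesi has recently shown that it is rectifiable. We prove a sharp quantitative form of these results in every Carnot group. For each horizontal direction $\nu$ and each $\lambda\in(0,1)$, a single intrinsic $\lambda$-Lipschitz graph covers the reduced boundary in a ball, except for a part whose perimeter is at most $C\lambda^{-2\kappa}$ times an excess. Here $\kappa$ is the number of layers needed to generate the vertical hyperplane orthogonal to $\nu$. No minimality or density bound is assumed, and the exponent is optimal for every group and every direction. We also prove a geometric lemma for all sets of finite perimeter, with exponent $2\max_\nu\kappa$, which is at most twice the step.
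\end{abstract}
\maketitle

\section{Introduction}

By De Giorgi's structure theorem \cite{DG}, almost all of the reduced boundary of a set of finite perimeter in $\R^n$ lies on countably many $C^1$ hypersurfaces. One often needs to know more, namely how much of the boundary a single graph captures and how fast the boundary flattens. The first question is answered by the Lipschitz approximation lemma of regularity theory, where the area missed by a $\lambda$-Lipschitz graph is of order $\lambda^{-2}$ times the excess. The second is answered by square function estimates, or \emph{geometric lemmas}, which go back to Dorronsoro \cite{Dor}. In this paper we answer both questions in Carnot groups.

Let $\G$ be a Carnot group of step $s$ and homogeneous dimension $Q$, with Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$. We fix a scalar product on $V=\g_1$ and assume $m=\dim V\ge2$. We write $d$ for the Carnot--Carath\'eodory distance, $|\cdot|$ for Haar measure, and $\bar x\in V$ for the horizontal component of $x\in\G$. A set $E$ of locally finite perimeter has a perimeter measure $\mu_E$, an inner normal $\nu_E$ and a reduced boundary $\mathcal FE$.

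De Giorgi's theorem was extended to step $2$ by Franchi, Serapioni and Serra Cassano \cite{FSSC} and to groups of type $\star$ by Marchi \cite{Mar}. In arbitrary groups, Ambrosio, Kleiner and Le Donne \cite{AKL} found a half-space among the blow-ups at almost every point. The first covering theorem valid in all groups rests on the following notion.

\begin{defn}
Let $C\subseteq\G$ be a nonempty open set invariant under dilations. A set $\Gamma$ has the \emph{$C$-cone property} if $\Gamma\cap xC=\emptyset$ for all $x\in\Gamma$.
\end{defn}

Don, Le Donne, Moisala and Vittone \cite[Theorem 1.5]{DLMV} proved that $\mathcal FE$ is a countable union of sets with a cone property. Their cones need not contain a horizontal direction, and they obtained intrinsic Lipschitz graphs only under an additional hypothesis on $\G$. Very recently Verzellesi \cite{Ver} settled the qualitative problem: in every Carnot group the blow-up is a half-space almost everywhere, and $\mathcal FE$ is rectifiable by intrinsic $C^1$ hypersurfaces. These theorems do not bound the size of any single piece.

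The quantitative results we know of concern step $2$. Lipschitz approximation was proved for perimeter minimizers in Heisenberg groups by Monti \cite{Mon}, and for almost minimizers in plentiful groups by Pinamonti, Stefani and Verzellesi \cite{PSV}. Building on work of Naor and Young \cite{NY1,NY2}, Chousionis, Li and Young \cite{CLY1,CLY2} proved the geometric lemma for intrinsic Lipschitz graphs in the Heisenberg groups $\mathbb H^n$, with exponent $2$ for $n\ge2$ and with the optimal exponent $4$ for $n=1$.

We shall work with the cones
\[
C(\nu,\lambda)=\{x\in\G:|\langle\bar x,\nu\rangle|>\lambda\,d(0,x)\},\qquad \nu\in V,\quad|\nu|=1,\quad 0<\lambda<1 .
\]
They contain $\exp(\nu)$, so a set with the $C(\nu,\lambda)$-cone property lies in an intrinsic Lipschitz graph \cite[Remark 5.1]{DLMV}. As $\lambda\to0$ they exhaust the complement of a vertical hyperplane. The cost of widening the cone is governed by an integer.

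\begin{defn}
For a unit vector $\nu\in V$ let $\w_\nu=\nu^\perp\oplus\g_2\oplus\dots\oplus\g_s$. We denote by $\kappa(\nu)$ the least $k$ such that $\nu^\perp\oplus\g_2\oplus\dots\oplus\g_k$ generates the Lie algebra $\w_\nu$, and we put $\kappa(\G)=\max_\nu\kappa(\nu)\le s$.
\end{defn}

Thus $\kappa\equiv1$ in $\R^m$ and in $\mathbb H^n$ for $n\geq2$, while $\kappa\equiv s$ in free groups. In the Engel group $\kappa(\nu)=3$ for one pair $\pm\nu$, and $\kappa(\nu)=2$ otherwise. By a \emph{half-space} with normal $\nu$ we mean a set $\{x:\langle\bar x,\nu\rangle>t\}$, and we count $\emptyset$ and $\G$ as (trivial) half-spaces. Our main result is the following.

\begin{thm}\label{th:main}
Let $\G$ be a Carnot group, let $\nu\in V$ be a unit vector and let $\kappa=\kappa(\nu)$. Given a set $E$ of locally finite perimeter, a ball $B=B(x_0,r_0)$ and a half-space $H$ with normal $\nu$, put
\[
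\cE=\int_{2B}|\nu_E-\nu|^2\,d\mu_E+\frac{|(E\sd H)\cap 2B|}{r_0}.
\]
Then there is a Borel function $f\colon\mathcal FE\cap B\to[0,1]$ such that
\begin{equation}\label{eq:main}
|\langle\bar y-\bar x,\nu\rangle|\le\big(f(x)+f(y)\big)\,d(x,y)\quad\text{for all }x,y\in\mathcal FE\cap B,
\qquad \int_Bf^{2\kappa}\,d\mu_E\le C\cE .
\end{equation}
In particular, for every $\lambda\in(0,1)$ the set $\Gamma=\{f\le\lambda/2\}$ has the $C(\nu,\lambda)$-cone property and
\begin{equation}\label{eq:lusin}
\mu_E(B\setminus\Gamma)\le C\lambda^{-2\kappa}\,\cE .
\end{equation}
The constants depend only on $\G$ and $\nu$. For every $\G$ and $\nu$, the factor $\lambda^{-2\kappa}$ has the optimal order as $\lambda\to0$.
\end{thm}

The volume term in $\cE$ cannot be omitted in general, since there are sets with constant normal that are not half-spaces \cite{FSSC,BLD}. Our second result concerns the numbers
\[
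\beta_E(x,r)=\inf\big\{r^{-Q}|(E\sd H)\cap B(x,r)|:H\text{ a half-space}\big\}.
\]

\begin{thm}\label{th:beta}
Let $E\subseteq\G$ have locally finite perimeter, and suppose that $|E\sd H|<\infty$ for some, possibly trivial, half-space $H$. Then
\begin{equation}\label{eq:beta}
\int_0^\infty\!\!\int_\G\beta_E(x,r)^{2\kappa(\G)}\,dx\,\frac{dr}{r^2}\le C(\G)\inf_{|\nu|=1}\int_\G|\nu_E-\nu|^2\,d\mu_E .
\end{equation}
In every Carnot group, \eqref{eq:beta} fails for all smaller exponents.
\end{thm}

If $E$ has finite perimeter, then $E$ or its complement has finite measure, so the left side of \eqref{eq:beta} is at most $C\mu_E(\G)$. (We do not claim that the exponent in this weaker inequality is optimal for each group.) In particular the exponent $2s$ is always admissible, and blow-ups flatten at a definite rate.

\begin{corollary}\label{cor:dini}
If $E$ has locally finite perimeter, then $\int_0^1\beta_E(x,r)^{2\kappa(\G)}\,\frac{dr}r<\infty$ for $\mu_E$-almost every $x$.
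\end{corollary}

The covering in \cite{DLMV} has no exceptional set. Proposition~\ref{prop:null} shows that, if the cones must contain a horizontal direction, an exceptional set is unavoidable whenever the criterion of \cite[Corollary 5.3]{DLMV} fails.

Both theorems come from one packing estimate, Theorem~\ref{th:pack}, for the boxes of height $h$ and length $L\geq h$ in which $E$ stops being flat. Several ingredients are borrowed. Monotone sets and the kinematic bound on non-monotonicity are due to Cheeger, Kleiner and Naor \cite{CK,CKN}. Packing conditions weighted by an aspect ratio come from \cite{NY2}. Lifting to a free group and stretching the tangential directions is the method of \cite{Ver}, where a recursion over scales gives summability for each fixed aspect ratio, with a constant depending on that ratio. We need the exact dependence, and summability over all ratios at once. Both follow from Lemma~\ref{l:codim}, which says that the set over which a monotone graph jumps has codimension \emph{strictly} greater than two. Its proof combines the adjoint action argument of \cite{AKL}, Federer's dimension reduction, and a further argument for the critical dimension. The results of \cite{NY1,NY2,Ver} are not used.

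Section~\ref{sec:prel} introduces the boxes and Section~\ref{sec:mono} studies monotone sets. The packing estimate is proved in Section~\ref{sec:pack}, and the inequalities above are deduced in Section~\ref{sec:proof}. Section~\ref{sec:ex} contains the examples that prove optimality.

\section{Preliminaries}\label{sec:prel}

We write $0$ for the identity, $\delta_r$ for the dilations, $e^v=\exp v$ and $\|x\|=d(0,x)$. Vectors of $\g$ act as left-invariant vector fields. A \emph{dyadic} number is an integer power of $2$. The letter $C_0$ denotes constants that depend only on $\G$. A nontrivial half-space is written $H=\{t_H>0\}$, where $t_H(x)=\langle\bar x,\nu_H\rangle+\mathrm{const}$ and $|\nu_H|=1$; for trivial half-spaces $t_H=\pm\infty$.

A set $E$ has locally finite perimeter if its horizontal gradient $D\one_E=\nu_E\mu_E$ is a Radon measure. The reduced boundary consists of the points $x\in\operatorname{spt}\mu_E$ at which $D\one_E(B(x,r))/\mu_E(B(x,r))$ tends to a unit vector, and it carries $\mu_E$. We use the isoperimetric inequalities of \cite{GN} and the following facts, which hold at $\mu_E$-almost every $x$.
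\begin{itemize}
\item[(P1)] Some sequence $\delta_{1/r_j}(x^{-1}E)$, $r_j\to0$, converges in $L^1_{\rm loc}$ to a half-space \cite[Theorem 1.2]{AKL}.
\item[(P2)] $\limsup_{r\to0}r^{-Q}\min\{|B(x,r)\cap E|,|B(x,r)\setminus E|\}\ge1/C_0$, and $\mu_E(B(x,r))=O(r^{Q-1})$ as $r\to0$; see \cite{Amb} and \cite[Theorem 4.16]{AKL}.
\end{itemize}

Let $v\in V\setminus\{0\}$. For almost every $y$, the function $t\mapsto\one_E(ye^{tv})$ agrees almost everywhere with one having locally finitely many jumps. Let $\ell(y,v)\in(0,\infty]$ be the length of its maximal interval of constancy around $0$, and put
\[
\NM(E)=\int_{\{|v|=1\}}\int_\G\frac{dy\,dv}{\ell(y,v)} .
\]

\begin{lemma}\label{l:NM}
For every unit vector $\nu$ we have $\NM(E)\le C_0\int|\nu_E-\nu|^2\,d\mu_E$.
\end{lemma}
\begin{proof}
On a line with unit direction $v$, the integral of $1/\ell$ counts the bounded intervals of constancy. Each of them has a downward jump at one endpoint. Slicing therefore gives $\int_\G dy/\ell(y,v)\le2\int\langle\nu_E,v\rangle^-\,d\mu_E$. Since $\ell$ is even in $v$, it suffices to integrate over $\{\langle v,\nu\rangle>0\}$. There $\langle\nu_E,v\rangle^-$ is at most $|\nu_E-\nu|$, and it vanishes outside a set of directions of measure $C_0|\nu_E-\nu|$.
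\end{proof}

Let $\F$ be the free Carnot group of step $\max\{s,3\}$ with first layer $V$. Let $q$ be its homogeneous dimension, $\B_a$ its ball of radius $a$ about $0$, and $\varpi\colon\F\to\G$ the canonical projection. Every $A\in GL(V)$ extends to an automorphism of $\F$, which is $\|A\|$-Lipschitz. Let $A(\nu,h,L)$ be the map that multiplies $\nu$ by $h$ and $\nu^\perp$ by $L$. If $0<h\le L$, then
\begin{equation}\label{eq:norm}
\|A(\nu',h',L')^{-1}A(\nu,h,L)\|\le\frac{h+L|\nu-\nu'|}{h'}+\frac L{L'} .
\end{equation}

\begin{defn}
Let $x\in\G$, let $\nu$ be a unit vector and let $h\le L$ be dyadic. The \emph{chart} $\tau=(x,\nu,h,L)$ is the map $\tau\colon\F\to\G$, $\tau(g)=x\,\varpi(A_\tau g)$, where $A_\tau=A(\nu,h,L)$. It has \emph{height} $h$ and \emph{size} $(h,L)$. It is \emph{round} if $h=L$, in which case $\nu$ is irrelevant. Its \emph{ancestors} are the charts $(x,\nu,h',L)$ with $h\le h'\le L$, including $\tau$ itself. We put
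\[
\tau_a=\tau(\B_a),\qquad \Delta_a(\tau;E,E')=|\B_a\cap\tau^{-1}(E\sd E')| .
\]
\end{defn}

The box $\tau_a$ is a ball for the Carnot--Carath\'eodory distance defined by the norm $|A_\tau^{-1}v|$, so $|\tau_a|=a^Q|\tau_1|$. Also $B(x,ah)\subseteq\tau_a\subseteq B(x,aL)$. Taking preimages under $\tau$ is a bijection between the half-spaces of $\G$ and those of $\F$.

If a chart $\tau'$ has centre $\tau(g_0)$, then $\tau'=\tau\circ\Psi$ with $\Psi(g)=g_0\,\Phi(g)$ and $\Phi=A_\tau^{-1}A_{\tau'}$. We call the charts \emph{$M$-comparable} if $\|g_0\|,\|\Phi\|,\|\Phi^{-1}\|\le M$ for some such $g_0$. Then $\Delta_a(\tau';\cdot,\cdot)\le M^q\Delta_{M+Ma}(\tau;\cdot,\cdot)$.

\begin{lemma}\label{l:transfer}
For every chart $\tau$, every $a>0$ and every measurable $Z\subseteq\G$,
\[
\frac{|\B_a\cap\tau^{-1}Z|}{|\B_{2a}|}\le\frac{|Z\cap\tau_a|}{|\tau_a|}\le2^Q\,\frac{|\B_{3a}\cap\tau^{-1}Z|}{|\B_a|}.
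\]
\end{lemma}
\begin{proof}
Let $u_b(y)=|\{g\in\B_b:y\,\varpi(A_\tau g)\in Z\cap\tau_a\}|$. By right invariance, $\int u_b=|\B_b||Z\cap\tau_a|$. On $\tau_a$ we have $u_{2a}\ge|\B_a\cap\tau^{-1}Z|$. The function $u_a$ vanishes outside $\tau_{2a}$ and is at most $|\B_{3a}\cap\tau^{-1}Z|$.
\end{proof}

\begin{lemma}\label{l:half}
Let $\tau=(x,\nu,h,L)$ and let $H,H'$ be half-spaces.
\begin{itemize}
\item[(i)] $|\B_a\cap\tau^{-1}\{|t_H|\le\gamma h\}|\le C_0a^{q-1}\gamma$ for all $a,\gamma>0$.
\item[(ii)] If $|t_H(x)|\le3h$, $|\nu_H-\nu|\le h/L$ and $\Delta_4(\tau;H,H')\le\gamma\le1/C_0$, then $H'$ is nontrivial and
$|t_H(x)-t_{H'}(x)|+L|\nu_H-\nu_{H'}|\le C_0\gamma h$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $t_H(\tau(g))=t_H(x)+\langle\bar g,A_\tau\nu_H\rangle$ and $|A_\tau\nu_H|\ge h$. The image of Haar measure on a ball under $g\mapsto\bar g$ has a bounded density, which is bounded below on smaller concentric balls. This gives (i) and reduces (ii) to Euclidean half-spaces. Since $|A_\tau\nu_H|\le2h$ in (ii), we get
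\[
(t_{H'}(x),A_\tau\nu_{H'})=c\,\big((t_H(x),A_\tau\nu_H)+O(\gamma h)\big)
\]
for some $c>0$. Hence $\nu_{H'}/c=(1+O(\gamma))\nu_H+O(\gamma h/L)$, so $c=1+O(\gamma)$ and the claim follows.
\end{proof}

The number $\kappa$ enters the upper bounds only through the next lemma.

\begin{lemma}\label{l:box}
Let $\kappa=\kappa(\nu)$. There are a neighbourhood $\mathcal O$ of $\nu$ in the unit sphere and $R_1\ge6$ such that, if $\tau=(x,\nu',h,L)$ with $\nu'\in\mathcal O$, $h\le r$ and $h^{\kappa-1}L\ge r^\kappa$, then
\[
\{y\in B(x,10r):|\langle\bar y-\bar x,\nu'\rangle|\le h\}\subseteq\tau_{R_1}.
\]
With $\kappa(\G)$ in place of $\kappa(\nu)$, one can take the whole sphere as $\mathcal O$.
\end{lemma}
\begin{proof}
We may assume $x=0$ and $r=1$. Write $y=we^{t\nu'}$ with $w\in\exp\w_{\nu'}$, $\|w\|\le11$ and $|t|\le h$. Choose an orthonormal basis $(Y_i)$ of $\nu'^\perp$ depending continuously on $\nu'$ near $\nu$. For $\nu'=\nu$, the subalgebra generated by all the vectors $\ad_{\nu'}^jY_i$ is an ideal, so it equals $\w_\nu$. By the definition of $\kappa$, those with $j<\kappa$ already generate it.

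By Chow's theorem, some finite product of the corresponding one-parameter groups takes the value $0$ at a point where it is a submersion onto $\exp\w_\nu$. By the implicit function theorem, for $\nu'$ near $\nu$ these products, with bounded parameters, cover a neighbourhood of $0$ of fixed size in $\exp\w_{\nu'}$. Taking powers, $w$ is a product of boundedly many factors $\exp(u\ad^j_{\nu'}Y_i)$ with $j<\kappa$ and $u$ bounded. Such a factor is the image under $\varpi\circ A_\tau$ of $\exp(uh^{-j}L^{-1}\ad^j_{\nu'}Y_i)\in\F$, and $h^jL\ge1$. This proves the inclusion. The last assertion follows by compactness.
\end{proof}

\section{Monotone sets in free groups}\label{sec:mono}

A measurable set $F\subseteq\F$ is \emph{monotone} if $\one_F$ agrees almost everywhere with a monotone function on almost every horizontal line. Equivalently,
\begin{equation}\label{eq:triple}
|\{g:\one_F(ge^{-tv})=\one_F(ge^{t'v})\ne\one_F(g)\}|=0
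\end{equation}
for almost all $v\in V$ and $t,t'>0$, and then for all of them by continuity of translations. The class $\cM$ of monotone sets is closed in $L^1_{\rm loc}$ and invariant under left translations and $GL(V)$. Let $F^+$ and $F^-$ be the essential supports of $\one_F$ and $1-\one_F$, and put $\partial F=F^+\cap F^-$.

Rigot \cite{Rig} proved that monotone sets have locally finite perimeter and minimize it locally. The usual comparison with $F\setminus B$ and $F\cup B$, together with the isoperimetric inequalities, gives the density estimates in (M1). The other statements below follow directly from them and from monotonicity.
\begin{itemize}
\item[(M1)] We have $|B(g,r)\cap F|\ge r^q/C_0$ for $g\in F^+$ and $|B(g,r)\setminus F|\ge r^q/C_0$ for $g\in F^-$. For $g\in\partial F$ we have $r^{q-1}/C_0\le\mu_F(B(g,r))\le C_0r^{q-1}$. Hence the $\rho$-neighbourhood of $\partial F$ has measure at most $C_0\rho r^{q-1}$ in any ball of radius $r$. The class $\cM$ is compact in $L^1_{\rm loc}$, and if $F_j\to F$, then limits of points of $F_j^\pm$ lie in $F^\pm$.
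\item[(M2)] If $H$ is a half-space and $|\B_a\cap(F\sd H)|\le\gamma\le1/C_0$, then within $\B_{a-1}$ we have $t_H\ge-C_0\gamma^{1/q}$ on $F^+$ and $t_H\le C_0\gamma^{1/q}$ on $F^-$.
\item[(M3)] If in addition $|t_H(0)|\le3$, $|v|=1$, $\langle v,\nu_H\rangle\ge c>0$ and $a>a'+1+(a'+5)/c$, then $v\one_F\ge0$ in $\B_{a'}$. Indeed, the lines with direction $v$ through $\B_{a'}$ cross the slab of (M2) inside $\B_{a-1}$.
\end{itemize}

Fix a set $E\subseteq\G$ of locally finite perimeter. We call $F\in\cM$ a \emph{$\delta$-model} for a chart $\tau$ if $|\B_{1/\delta}\cap(\tau^{-1}E\sd F)|\le\delta$. Models can be transported: if $\tau'=\tau\circ\Psi$ is $M$-comparable to $\tau$, then $\Psi^{-1}F$ is a $\delta'$-model for $\tau'$, where $\delta'\to0$ as $\delta\to0$ with $M$ fixed.

\begin{lemma}\label{l:model}
For every $\delta>0$ there is $j\in\mathbb N$, independent of $E$, such that every chart $\tau$ without a $\delta$-model satisfies
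\[
|\{(g,v)\in\B_j\times V:|v|\le j,\ \ell(\tau(g),A_\tau v)\le j\}|\ge1/j .
\]
\end{lemma}
\begin{proof}
Otherwise take a counterexample for each $j$. Let $F_j\subseteq\F$ be the pulled-back set and $\ell_j$ its length function. Along a subsequence, for almost every $v$ the sets $\{\ell_j(\cdot,v)\le a\}$ tend locally to $0$ in measure, for each $a$.

Fix such a $v$ and $|t|\le1$. If $\ell_j(g,v)>1$ and $\one_{F_j}(ge^{tv})\neq\one_{F_j}(g)$, then $g$ lies, on its line, within $|t|$ of an endpoint of an interval of constancy of length greater than $1$. Hence $|\B_a\cap(F_j\sd F_je^{tv})|\le C(a,v)|t|+o(1)$, uniformly in $t$. Choose a basis of such vectors $v$. Every element of $\B_t$ is a product of boundedly many factors $e^{t_iv_i}$, with $v_i$ in the basis and $t_i=O(t)$. By the Kolmogorov--Riesz criterion, a subsequence of $(F_j)$ converges in $L^1_{\rm loc}$ to a set $F$.

For $F_j$, the set in \eqref{eq:triple} is essentially contained in $\{\ell_j(\cdot,v)\le t+t'\}$. So $F\in\cM$, and $F$ is a $\delta$-model for large $j$, a contradiction.
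\end{proof}

Fix a unit vector $X\in V$, and let $v^\perp$ be the component of $v$ orthogonal to $X$. We say that $F$ has \emph{slope at most $\gamma$ over $X$} in an open set if $v\one_F\ge0$ there whenever $\langle v,X\rangle\ge\gamma|v^\perp|$.

Let $\W=\exp\w$ be the vertical hyperplane of $\F$ orthogonal to $X$. In the coordinates $g=we^{tX}$, Haar measure is $dw\,dt$. The automorphisms $\alpha_\lambda=A(X,1,\lambda)$, $\lambda\ne0$, grade the Lie algebra of $\F$ so that $X$ has degree $0$ and $\w$ is the sum of the positive degrees. In this section, degrees refer to this grading. We give $\W$ a left-invariant distance that is homogeneous for the maps $\alpha_\lambda$. Its balls $B_\W(w,r)$ have measure $cr^D$, and $D>2$ because $\F$ has step at least $3$.

Fix $t_0<t_1$ and put $J=(t_0-1,t_1+1)$. For $\lambda,\vartheta\ge0$ define
\begin{align*}
\Sigma_\lambda(F)&=\{w\in\W:\overline B_\W(w,\lambda)e^{t_0X}\text{ meets }F^+\text{ and }\overline B_\W(w,\lambda)e^{t_1X}\text{ meets }F^-\},\\
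\cK(\vartheta)&=\{F\in\cM:F\text{ has slope at most $\vartheta$ over $X$ in }B_\W(0,1/\vartheta)e^{JX}\}.
\end{align*}
The rescaled sets $F_{w,r}=\alpha_{1/r}(w^{-1}F)$ satisfy $\Sigma_\lambda(F)=w\,\alpha_r\Sigma_{\lambda/r}(F_{w,r})$. By (M1),
\begin{equation}\label{eq:usc}
F_j\to F,\quad\lambda_j\to0,\quad w_j\in\Sigma_{\lambda_j}(F_j),\quad w_j\to w\qquad\Longrightarrow\qquad w\in\Sigma_0(F).
\end{equation}

\begin{lemma}\label{l:null}
If $F\in\cK(0)$, then $\Ha^{D-2}(\Sigma_0(F))=0$.
\end{lemma}
\begin{proof}
In $\Omega=\W e^{JX}$ we have $X\one_F\ge0$, and $Y\one_F=0$ for $Y\in X^\perp$. Suppose the lemma is false. Among all counterexamples $F$ and all graded subalgebras $\h$ with $X^\perp\subseteq\h\subseteq\w$ that annihilate $\one_F$ in $\Omega$, choose a pair with $\dim\h$ maximal. If $[X,\h]\subseteq\h$, then $\h$ is an ideal and so equals $\w$. In that case $F$ is a half-space in $\Omega$ and $\Sigma_0(F)=\emptyset$. Hence $[X,\h]\not\subseteq\h$.

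\emph{Step 1: a new monotone direction.} Let $\mathcal C$ be the closed convex cone generated by $\h$ and $\Ad_{\exp\h}X$. Right translations by $\exp\h$ preserve $\Omega$ and $F\cap\Omega$, so $Z\one_F\ge0$ in $\Omega$ for all $Z\in\mathcal C$. The cone is invariant under $\Ad_{\exp\h}$ and under $\alpha_{-1}$.

Let $Z\in\mathcal C\setminus\h$ be homogeneous of maximal degree $k$. We claim that $[\h,Z]\subseteq\h$. If not, take a homogeneous $Y\in\h$ with $[Y,Z]\notin\h$, and the largest $n$ with $\ad_Y^nZ\notin\h$. Modulo $\h$, the vectors $n!\,t^{-n}\Ad_{\exp(tY)}Z$ tend to $\ad^n_YZ$ as $t\to\infty$. So $\ad_Y^nZ\in\mathcal C$, against the choice of $k$.

It follows that $k\ge1$ and that $\h+\R Z$ is a graded subalgebra of $\w$. If $k=1$, then $-Z=\alpha_{-1}Z\in\mathcal C$, so $Z\one_F=0$ in $\Omega$, against the choice of $\h$. Thus $k\ge2$.

\emph{Step 2: the measure $\omega=Z\one_F$ has zero density.} On the slice $\W e^{tX}$, the field $Z$ acts as the left-invariant field $\Ad_{\exp(tX)}Z$ of $\W$, which also has degree $k$. Therefore $\omega=\omega_t\otimes dt$ on $\Omega$, with positive measures $\omega_t$ on $\W$. Testing with a cutoff function gives
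\begin{equation}\label{eq:frost}
\omega_t(B_\W(w,r))\le Cr^{D-k}.
\end{equation}
Put $\bar\omega=\int_J\omega_t\,dt$. We claim that $\bar\omega(B_\W(w,r))=o(r^{D-k})$ for $\Ha^{D-2}$-almost every $w$.

Otherwise the upper density is bounded below on a bounded Borel set $\Sigma'$ with $\Ha^{D-2}(\Sigma')>0$. By the density theorem \cite[2.10.19]{Fed}, $\Ha^{D-k}(\Sigma')\le C\bar\omega(\Sigma')<\infty$. This forces $k=2$. It also shows that the cylinder $P=\Sigma'e^{JX}$ is Haar negligible and that $\omega'=\omega\llcorner P$ is not zero.

Let $v$ be $X$ or a vector of $X^\perp$. Then $\omega'$ is absolutely continuous with respect to a $\sigma$-finite measure $\omega^v$ that is invariant under the flow of $v$. For $v=X$ take $(\Ha^{D-2}\llcorner\Sigma')\otimes dt$ and use \eqref{eq:frost}. For $v\in X^\perp$ take $\omega$, since $vZ\one_F=Zv\one_F+[v,Z]\one_F=0$ in $\Omega$. By invariance and Fubini's theorem, a Borel set that meets every line with direction $v$ in zero length is $\omega^v$-negligible, hence $\omega'$-negligible.

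By Chow's theorem there are such vectors $v_1,\dots,v_n$ for which the polynomial map $\Theta(u)=e^{u_1v_1}\cdots e^{u_nv_n}$ is a submersion somewhere, hence almost everywhere. Define
\[
P_n=P,\qquad P_{i-1}=\big\{g\in P_i:|\{u\in\R:ge^{uv_i}\in P_i\}|>0\big\}.
\]
By the previous paragraph each $P_i$ has full $\omega'$-measure, so there is $g\in P_0$. Then $g\,\Theta(u)\in P$ for a set of $u\in\R^n$ of positive measure. This contradicts $|P|=0$ and proves the claim.

\emph{Step 3: blow-up.} At $\Ha^{D-2}$-almost every point of a set, its Hausdorff content $\Ha^{D-2}_\infty$ has positive upper density \cite[2.10.19]{Fed}. So we find $w\in\Sigma_0(F)$ as in Step~2 and $r_j\to0$ such that $\Ha_\infty^{D-2}(\Sigma_0(F_{w,r_j})\cap\overline B_\W(0,1))\ge c>0$. We may assume that $F_{w,r_j}\to F'\in\cK(0)$. By \eqref{eq:usc}, any open cover of $\Sigma_0(F')\cap\overline B_\W(0,1)$ eventually covers these sets, so $F'$ is a counterexample too. The mass of $Z\one_{F_{w,r}}$ on $B_\W(0,a)e^{JX}$ is $r^{k-D}\bar\omega(B_\W(w,ar))$, which tends to $0$. Thus $\h+\R Z$ annihilates $\one_{F'}$ in $\Omega$, against the choice of $\h$.
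\end{proof}

\begin{lemma}\label{l:codim}
There are $\vartheta>0$, $b>2$ and $C$, depending on $t_0,t_1$, such that
$|\Sigma_\lambda(F)\cap\overline B_\W(0,1)|\le C\lambda^b$ for all $F\in\cK(\vartheta)$ and $\lambda>0$.
\end{lemma}
\begin{proof}
For some $\vartheta\in(0,\frac12]$ the following holds. For each $F\in\cK(\vartheta)$, the set $\Sigma_\vartheta(F)\cap\overline B_\W(0,1)$ is covered by balls $B_\W(w_i,r_i)$ with
\[
w_i\in\overline B_\W(0,1),\qquad\vartheta\le r_i\le\tfrac12,\qquad\textstyle\sum_ir_i^{D-2}\le\frac12 .
\]
Indeed, counterexamples with $\vartheta\to0$ would subconverge to a set in $\cK(0)$. Lemma~\ref{l:null} gives a finite cover for the limit, and by \eqref{eq:usc} this cover eventually works along the sequence.

Define $b>2$ by $\vartheta^{2-b}=2$, so that $\sum r_i^{D-b}\le1$. Choose $C$ so that the asserted bound is trivial for $\lambda\ge\vartheta$. Suppose it holds for all $\lambda\ge2^{-n}\vartheta$, and let $2^{-n-1}\vartheta\le\lambda<\vartheta$. Since $F_{w_i,r_i}\in\cK(\vartheta)$, the measure in question is at most $\sum r_i^D\,C(\lambda/r_i)^b\le C\lambda^b$. The lemma follows by induction.
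\end{proof}

Given $R',\eta'>0$ and $\Phi\in GL(V)$, the set of non-flat points of $F$ is
\[
N(F,\Phi)=\{g\in\F:|\B_{R'}\cap(\Phi^{-1}(g^{-1}F)\sd H)|>\eta'\text{ for every half-space }H\}.
\]

\begin{prop}\label{p:mono}
For all $R',\eta'>0$ there are $b>2$ and $c,C>0$ with the following properties.
\begin{itemize}
\item[(i)] Let $\gamma,\lambda\in(0,1]$ and $0<\rho\le c\gamma$. If $F\in\cM$ has slope at most $\gamma$ over $X$ in $\B_2$, then
\[
|\B_1\cap N(F,A(X,\rho,\lambda\rho/\gamma))|\le C\rho\lambda^b .
\]
\item[(ii)] $\sup_{F\in\cM}|\B_1\cap N(F,\rho\,\mathrm{Id})|=o(\rho)$ as $\rho\to0$.
\end{itemize}
\end{prop}
\begin{proof}
By rotation invariance the constants will not depend on $X$. We first show that, for a large $T>R'+1$ and some $b>2$,
\begin{equation}\label{eq:unit}
|\B_1\cap N(F,\alpha_\lambda)|\lesssim\lambda^b\quad\text{if $F$ has slope at most $1$ over $X$ in }\B_T .
\end{equation}
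Put $I=[-R'-1,R'+1]$. For $g=we^{tX}\in\B_1$ we have $g\,\alpha_\lambda\B_{R'}\subseteq\overline B_\W(w,C\lambda)e^{IX}$. Divide $I$ into finitely many intervals $[t_0,t_1]$ of length $\eta''$. Suppose that $w\notin\Sigma_{C\lambda}(F)$ for each of them. Since $X\one_F\ge0$, the set $F$ then agrees in this cylinder with a half-space with normal $X$, outside a slab of thickness $2\eta''$. For small $\eta''$ this gives $g\notin N(F,\alpha_\lambda)$. On the other hand, $F_{w,\vartheta}\in\cK(\vartheta)$ for all the relevant $w$ and intervals, if $T$ is large. So Lemma~\ref{l:codim}, applied in finitely many balls of radius $\vartheta$, proves \eqref{eq:unit}.

(i) Let $A=A(X,\rho,\rho/\gamma)$ and $c=1/T$. Take a maximal disjoint family of sets $g_iA\B_{1/2}$ with $g_i$ in the set to be estimated. The sets $g_iA\B_1$ cover it, and the sets $g_iA\B_T\subseteq\B_2$ have bounded overlap. Each $F_i=A^{-1}(g_i^{-1}F)$ has slope at most $1$ in $\B_T$, and $\partial F_i$ meets $\B_{R'}$. Hence $X\one_{F_i}(\B_T)\gtrsim\mu_{F_i}(\B_T)\gtrsim1$, that is, $\rho\,X\one_F(g_iA\B_T)\gtrsim|A\B_1|$. Summing gives $\sum_i|g_iA\B_1|\lesssim\rho$. Now apply \eqref{eq:unit} to each $F_i$.

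(ii) By compactness it suffices to consider $F_j\to F$ in $\cM$ and $\rho_j\to0$. Fix $\gamma\in(0,1)$. By (P1) and (M1)--(M3), $\Ha^{q-1}$-almost every point of $\partial F$ is the centre of a small ball $B$ such that, for large $j$, the set $F_j$ has slope at most $\gamma$ in $2B$ over some direction. By Vitali's lemma and (M1), the compact set $\partial F\cap\overline\B_1$ is covered by finitely many such balls with $\sum r_i^{q-1}\le C_0$, and finitely many other balls with $\sum r_i^{q-1}\le\gamma$.

The set $N(F_j,\rho_j\mathrm{Id})$ lies within $R'\rho_j$ of $\partial F_j$, so for large $j$ these balls cover its part in $\B_1$. In balls of the first kind use (i), rescaled, with $\lambda=\gamma$. In the others use (M1). The total is at most $C\rho_j(\gamma^b+\gamma)$, and $\gamma$ is arbitrary.
\end{proof}

\section{A packing estimate}\label{sec:pack}

Let $E\subseteq\G$ have locally finite perimeter, with $|E\sd H_\infty|<\infty$ for some half-space $H_\infty$. Let $R_1\ge6$ be given. We fix, in this order, a sufficiently small $\eps>0$, a sufficiently large $R\ge10^4$ and a sufficiently small $\eta\in(0,\eps)$. They do not depend on $E$. Constants implicit in $\lesssim$ may depend on them.

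\begin{defn}
A chart $\tau=(x,\nu,h,L)$ is
\begin{itemize}
\item \emph{anchored} at a half-space $H$ if $\nu_H=\nu$, $|t_H(x)|\le2h$ and $\Delta_{100}(\tau';E,H)\le\eps$ for every ancestor $\tau'$;
\item \emph{admissible} if it is anchored or round;
\item \emph{flat} if $\Delta_R(\tau;E,H^*)\le\eta$ for some half-space $H^*$, called a \emph{witness};
\item \emph{clear} if all its ancestors are flat;
\item \emph{bad} if it is admissible and not flat.
\end{itemize}
\end{defn}

Ancestors of admissible charts are admissible. Let $U(h,L)$ be the union of the boxes $\tau_1$ over all bad charts of size $(h,L)$, and put
\[
\cS_L=\sum_{h\le L}\frac h{L^2}\,|U(h,L)| .
\]
All sums over heights and lengths are dyadic. A box is thus counted with its base area $|\tau_1|/h$ times the squared angle $(h/L)^2$.

\begin{thm}\label{th:pack}
We have $\sum_L\cS_L\lesssim\NM(E)$.
\end{thm}

The purpose of anchoring is to prevent thin boxes with different directions from overlapping.

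\begin{lemma}\label{l:vitali}
If $\tau,\tau'$ are anchored charts of size $(h,L)$ and $\tau_4\cap\tau_4'\ne\emptyset$, then $|\nu-\nu'|\le h/L$.

Consequently, every family of admissible charts of size $(h,L)$ has a countable subfamily whose boxes $\tau'_1$ are disjoint and whose boxes $\tau_4'$ have bounded overlap, with this property: for each $\tau$ in the family there is a selected $\tau'$ such that $\tau_a\subseteq\tau'_{7a}$ for all $a\ge1$, and $|\nu-\nu'|\le h/L$ if $h<L$.
\end{lemma}
\begin{proof}
Let $H,H'$ be the anchors. Let $h'\in[h,L]$ be the least dyadic number with $|\nu-\nu'|\le2h'/L$, and let $\sigma,\sigma'$ be the ancestors of height $h'$. By \eqref{eq:norm}, $\sigma=\sigma'\circ\Psi$ for a $4$-biLipschitz map $\Psi$ with $\Psi(\B_4)\subseteq\B_{36}$. So $\Delta_4(\sigma;H,H')\le C_0\eps$, and Lemma~\ref{l:half} gives $|\nu-\nu'|\le h'/L$. By minimality, $h'=h$. For the second part take a maximal subfamily with disjoint boxes $\tau_1'$, and use \eqref{eq:norm} and volume comparison.
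\end{proof}

\begin{lemma}\label{l:prop}
Let $\tau=(x,\nu,h,L)$ be clear and anchored at $H$, and let $H^*$ be a witness for $\tau$. Then $H^*$ is nontrivial, and its normal $\nu^*$ satisfies
\begin{equation}\label{eq:drift}
|t_{H^*}(x)-t_H(x)|+L|\nu^*-\nu|\le C_0\eps h .
\end{equation}
Moreover, a chart $(x',\nu^*,h',L')$ is anchored at $H^*$ whenever
\[
x'\in\tau_{R_1},\qquad h'\ge h/2,\qquad2^{-Q}L\le L'\le2^QL,\qquad|t_{H^*}(x')|\le2h' .
\]
\end{lemma}
\begin{proof}
Let $\tau^i$ be the ancestor of height $2^ih$ and $H_i$ a witness for it, with $H_0=H^*$. Lemma~\ref{l:half}(ii) gives \eqref{eq:drift}, and likewise for $H_i$ with $2^ih$ in place of $h$. We can therefore apply it to $H_i$ and $H_{i+1}$, which satisfy $\Delta_4(\tau^i;H_i,H_{i+1})\le C_0\eta$. Summing a geometric series,
\[
|t_{H_i}(x)-t_{H^*}(x)|+L|\nu_{H_i}-\nu^*|\le C_0\eta\,2^ih .
\]
By Lemma~\ref{l:half}(i), $\Delta_R(\tau^i;E,H^*)\le C(R)\eta$ for all $i$. Every ancestor of the new chart is $C(Q,R_1)$-comparable to the $\tau^i$ of nearest height. The claim follows if $R$ is large and then $\eta$ is small.
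\end{proof}

\begin{lemma}\label{l:apriori}
We have $\cS_L\lesssim|E\sd H_\infty|/L$.
\end{lemma}
\begin{proof}
Let $\nu_\infty$ be the normal of $H_\infty$, or any unit vector if $H_\infty$ is trivial. Let $\tau=(x,\nu,h,L)$ be bad. Let $\tau'$, of height $h'$, be its tallest ancestor with $\Delta_R(\tau';E,H_\infty)>\eta$. If $h'<L$, then Lemma~\ref{l:half} in the next ancestor gives $|\nu-\nu_\infty|\le h'/L$. So in all cases each $y\in\tau_1$ satisfies
\[
|\{g\in\B_{C_0R}:y\,\varpi(A(\nu_\infty,h',L)g)\in E\sd H_\infty\}|\gtrsim1 .
\]
For fixed $h'$ and $L$, such points $y$ form a set of measure $\lesssim|E\sd H_\infty|$, by Fubini's theorem. Finally, $\sum_{h\le h'\le L}hL^{-2}\le4/L$.
\end{proof}

For $\delta>0$ let $U_\delta(h,L)$ be the union of the boxes $\tau_1$ over the admissible charts of size $(h,L)$ that have no $\delta$-model. Put $\cT_L=\sum_{h\le L}hL^{-2}|U_\delta(h,L)|$.

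\begin{lemma}\label{l:pay}
For every $\delta>0$ there is $C_\delta$ such that, for all $L_0$,
\[
\sum_{L\ge L_0}\cT_L\le\frac18\sum_{L\ge L_0}\cS_L+C_\delta\NM(E).
\]
\end{lemma}
\begin{proof}
Take $j$ from Lemma~\ref{l:model}, then $n$ with $(n+2)2^{-n}\le1/j$, then a large dyadic $M$. Let $\tau=(x,\nu,h,L)$ be admissible with no $\delta$-model. If $Mh\le L$, start from its ancestor $\sigma^0$ of height $Mh$. As long as $\sigma^i$ is clear, Lemma~\ref{l:prop} produces the next in a sequence of anchored charts
\[
\sigma^i=(x,\nu_i,2^iMh,2^iL),\qquad|\nu_i-\nu|\le iMh/L .
\]

Suppose that some $\sigma^i$ with $i<n$ is not clear. It has a bad ancestor $\sigma$, and $\tau_1\subseteq\sigma_2$ by \eqref{eq:norm}. By Lemma~\ref{l:vitali}, such charts $\tau$ contribute to $\cT_L$ at most
\[
C_0\sum_h\frac h{L^2}\sum_{i<n}\sum_{h'\ge Mh}|U(h',2^iL)|\le\frac{C_04^n}M\sum_{i<n}\cS_{2^iL}.
\]
For large $M$ this gives the first term of the estimate.

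For each remaining chart, either $Mh>L$, or $\sigma^n$ is anchored and $\tau_j\subseteq\sigma^n_1$. Suppose two of them have size $(h,L)$ and their boxes $\tau_j$ meet. By Lemma~\ref{l:vitali} applied to the charts $\sigma^n$, or trivially if $Mh>L$, their normals differ by at most $(2n+1)Mh/L$. So they are comparable, with a constant depending on $\delta$. Therefore, in a subfamily given by Lemma~\ref{l:vitali}, even the boxes $\tau_j$ have bounded overlap.

Let $\psi_L(y)$ be the measure of the set of unit vectors $v$ with $\ell(y,v)\le j^2L$. By Lemmas~\ref{l:model} and~\ref{l:transfer}, $\tau_j$ contains a set of points $y$ of measure at least $c_\delta|\tau_1|$ for which
\[
|\{u\in V:|u|\le jL,\ \ell(y,u)\le j\}|\ge c_\delta hL^{m-1}.
\]
At these points $\psi_L(y)\ge c'_\delta h/L$. So the remaining charts contribute at most
\[
C_\delta\sum_h\frac h{L^2}\,|\{\psi_L\ge c'_\delta h/L\}|\le\frac{C_\delta'}L\int_\G\psi_L .
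\]
It remains to note that $\sum_LL^{-1}\int\psi_L\le2j^2\NM(E)$.
\end{proof}

Call a bad chart \emph{regular} if each of its ancestors has a $\delta$-model. We show next that a regular bad chart lies near a much longer bad chart.

\begin{lemma}\label{l:parent}
There is a dyadic $c_1<1$ such that the following holds when $K$ is a large dyadic number and $\delta$ is small in terms of $K$. For every regular bad chart $\tau=(x,\nu,h,L)$ there is a bad chart $\sigma=(z,\nu',h',KL)$, all of whose other ancestors are flat, such that $h'\ge c_1h$ and
\begin{equation}\label{eq:inv}
|\nu'-\nu|\le2\max\{h,h'\}/L .
\end{equation}
Moreover, $z\in\tau_3$ if $h<L$, and $z\in\tau_R$ if $h=L$.
\end{lemma}
\begin{proof}
Let $F$ be a model for $\tau$. Since $\tau$ is not flat, there is $g_0\in\partial F\cap\B_R$. If $h<L$, then $\tau$ is anchored at some $H$, and we can take $g_0\in\B_3$. Put $z=\tau(g_0)$. If $h<L$, then (M2) gives $|t_H(z)|\le C_0\eps^{1/q}h$.

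We construct admissible charts $\sigma=(z,\nu',h',KL)$ satisfying \eqref{eq:inv}, for $h'=KL,KL/2,\dots,c_1h$, starting from the round one. If one of them is not clear, its tallest non-flat ancestor proves the lemma. So assume that the current chart $\sigma$ is clear, with witness $H^*$.

Let $\tau'$ be the ancestor of $\tau$ whose height is nearest to $h'$. Let $F'$ be a model for it, with $F'=F$ if $\tau'=\tau$. Put $g_1=A_{\tau'}^{-1}A_\tau g_0$ and $\Psi(g)=A_\sigma^{-1}A_{\tau'}(g_1^{-1}g)$, so that $\tau'=\sigma\circ\Psi$. By \eqref{eq:inv}, the two charts are comparable with a constant depending only on $K,c_1,R$. For small $\delta$, the set $\Psi(F')$ is thus $2\eta$-close to $\sigma^{-1}H^*$ in $\B_R$. If $H^*$ is nontrivial, with normal $\nu^*$, then $|A_\sigma\nu^*|\le2h'$, by \eqref{eq:drift} or because $\sigma$ is round. So (M2) shows that, within $\B_{R-1}$,
\begin{equation}\label{eq:squeeze}
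\pm\,t_{H^*}\circ\sigma\ge-C_0\eta^{1/q}h'\quad\text{on }\Psi(F')^\pm .
\end{equation}

\emph{The next chart is anchored.} The segment $\{g_1e^{t\nu}:|t|\le\frac1{10}\}$ meets $\partial F'$. If $\tau'=\tau$, it does so at $g_1$. Otherwise this follows from (M2) applied to $F'$ and $\tau'^{-1}H$, and the height of $\tau'$ is at most $h'$. In both cases \eqref{eq:squeeze} at this boundary point gives $|t_{H^*}(z)|\le h'$. In particular $H^*$ is nontrivial, and a round $\sigma$ is anchored at $H^*$. By Lemma~\ref{l:prop}, the chart $(z,\nu^*,h'/2,KL)$ is anchored.

\emph{It satisfies \eqref{eq:inv}.} This is trivial if $h=L$ or $h'>L$. Let $h<L$ and $h\le h'\le L$. Then $\Psi(\B_4)\subseteq\B_{28}$, so \eqref{eq:squeeze} and Lemma~\ref{l:half}(i) give $\Delta_4(\tau';H,H^*)\le2\eps+C_0\eta^{1/q}$. By Lemma~\ref{l:half}(ii), $|\nu^*-\nu|\le h'/L$. In each later step, where $h'<h$, the normal changes by at most $h'/(KL)$, and these changes add up to less than $h/L$.

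\emph{The chart with $h'=c_1h$ cannot be clear.} Suppose it is. Take $X=\nu'$ in the notation of Section~\ref{sec:mono}. We have $A_\sigma^{-1}A_\tau=\alpha_{1/K}\Phi$ with $\|\Phi\|\le4/c_1$. For large $K$, therefore, $\Psi(\B_R)$ lies in the union of the lines $we^{\R X}$ with $w\in\W\cap\B_1$. These lines cross the slab $\{|t_{H^*}\circ\sigma|\le h'\}$ inside $\B_{10}$. By \eqref{eq:squeeze} and monotonicity, $\Psi(F)$ agrees with $\sigma^{-1}H^*$ outside the slab, along almost every such line. Lemma~\ref{l:half}(i) now gives
\[
\Delta_R(\tau;E,H^*)\le\delta+C_0R^{q-1}c_1<\eta,
\]
provided $c_1$ is small in terms of $R$ and $\eta$. But $\tau$ is not flat.
\end{proof}

\begin{lemma}\label{l:contract}
There are a dyadic $K>1$ and $\delta>0$ such that $\cS_L\le\frac14\cS_{KL}+2\cT_L$ for all $L$.
\end{lemma}
\begin{proof}
If a bad chart of size $(h,L)$ is not regular, its box lies in $U_\delta(h',L)$ for some $h'\ge h$. Such charts contribute at most $2\cT_L$.

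For the regular ones we choose large dyadic numbers $M,\Lambda,K$, in this order, and then a small $\delta$. Given a regular bad $\tau=(x,\nu,h,L)$, take $\sigma$ from Lemma~\ref{l:parent}, and let $\hat\sigma$ be its ancestor of height $\hat h=\min\{Mh',KL\}$. This chart is either round, or anchored and flat. The ratio
\[
\rho=h/\hat h\le\max\{(c_1M)^{-1},K^{-1}\}
\]
is as small as we wish, and $\tau_4\subseteq\hat\sigma_{28}$ by \eqref{eq:norm}. (If $h=L$, use $\|A_{\hat\sigma}^{-1}A_\tau\|\le\rho$.)

For each $\hat h$, apply Lemma~\ref{l:vitali} to the charts $\hat\sigma$. Since $\hat\sigma_1\subseteq\sigma_M$, the selected charts $\sigma'$ satisfy
\[
\sum_{\sigma'}\frac{\hat h}{(KL)^2}\,|\sigma_1'|\le C_1\cS_{KL},
\]
where $C_1$ depends on $M$ but not on $\Lambda$ or $K$. Each $\tau$ is assigned to a selected $\sigma'=(z',\nu',\hat h,KL)$ with $\tau_4\subseteq\sigma'_{200}$ and $|\nu-\nu'|\le3\hat h/L$. Fix $\sigma'$, and let $Z_\rho$ be the union of the boxes $\tau_1$ of height $\rho\hat h$ assigned to it. It suffices to prove that
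\begin{equation}\label{eq:goal}
\sum_\rho\rho K^2\,\frac{|Z_\rho|}{|\sigma_1'|}\le\frac1{4C_1}.
\end{equation}

\emph{The range $\rho\le K^{-3}$.} Since $Z_\rho\subseteq\sigma'_{200}$, these terms add up to at most $C_0/K$.

If some assigned $\tau$ has $\rho>K^{-3}$, it is $C(K)$-comparable to $\sigma'$. We may then fix a $\delta'$-model $F$ for $\sigma'$, with $\delta'$ as small as we wish in terms of $K$.

\emph{The range $K^{-3}<\rho\le(\Lambda K)^{-1}$.} Here $h<L$, so $\tau$ is anchored. Let $(v_i)$ be an orthonormal basis of $V$ and put $P=\bigcup_i(E\sd Ee^{hv_i})$. For some $i$, the vector $hA_\tau^{-1}v_i$, which has length at most $1$, has a component of size at least $m^{-1/2}$ along $\nu$. Comparison with the anchor and Lemma~\ref{l:transfer} give $|P\cap\tau_4|\gtrsim|\tau_1|$. By Lemma~\ref{l:vitali}, $|Z_\rho|\lesssim|P\cap\sigma'_{200}|$. Since $|hA_{\sigma'}^{-1}v_i|\le\rho$, (M1) and Lemma~\ref{l:transfer} bound this by a constant times $(\rho+\delta')|\sigma_1'|\le2\rho|\sigma'_1|$. So these terms add up to $\lesssim\Lambda^{-2}$.

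\emph{The range $\rho K>\Lambda^{-1}$.} Put $\theta=h/L$ and $\theta'=\hat h/(KL)=\theta/(\rho K)$. If $\sigma'$ is not round, it is anchored and flat, so by (M3) the set $F$ has slope at most $1$ over $\nu'$ in $\B_{1000}$. We claim that
\begin{equation}\label{eq:tilt}
|\nu-\nu'|\le2(\theta+\theta').
\end{equation}
This is trivial if $\tau$ or $\sigma'$ is round. Otherwise, if \eqref{eq:tilt} fails, the vector $v=\nu'-\nu$ satisfies $\langle v,\nu'\rangle\ge\theta'|v|$ and $\langle v,\nu\rangle\le-\theta|v|$. By the first inequality, the model $F$, transported to $\tau$, is nondecreasing in $\B_4$ along $A_\tau^{-1}v$. By the second, this vector makes an angle of at least $3\pi/4$ with $\nu$. This is impossible, because the transported model is $2\eps$-close to a half-space with normal $\nu$ whose boundary meets $\overline\B_2$.

Now let $g\in\B_{600}$ satisfy $\sigma'(g)\in Z_\rho$, say $\sigma'(g)\in\tau_1$. The chart $(\sigma'(g),\nu',h,L)$ is the map $g'\mapsto\sigma'(g\,A(\nu',\rho,1/K)g')$. By \eqref{eq:tilt}, it is $C_0(1+(\rho K)^{-1})$-comparable to $\tau$, which is not flat. As $\delta'$ is small, we reach the following conclusions.

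If $\rho K>\Lambda$, then $g\in N(F,A(\nu',\rho,1/K))$, with $R',\eta'$ depending only on $R,\eta$. Also $\sigma'$ is not round, since $\theta'<1$. We choose $M$ and $K$ so large that $\rho\le c$ in Proposition~\ref{p:mono}(i). We apply it with $\gamma=1$ and $\lambda=(\rho K)^{-1}$, in finitely many unit balls. With Lemma~\ref{l:transfer} this gives $|Z_\rho|\lesssim\rho(\rho K)^{-b}|\sigma'_1|$. Because $b>2$, these terms add up to $\lesssim\Lambda^{2-b}$.

If $\Lambda^{-1}<\rho K\le\Lambda$, then $g\in N(F,K^{-1}\mathrm{Id})$, with $R',\eta'$ depending also on $\Lambda$. By Proposition~\ref{p:mono}(ii), $|Z_\rho|\le o(1/K)|\sigma_1'|$. For fixed $\Lambda$, the sum of these terms tends to $0$ as $K\to\infty$.

Taking $\Lambda$ and then $K$ large gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pack}]
By Lemmas~\ref{l:contract} and~\ref{l:pay},
\[
\sum_{L\ge L_0}\cS_L\le\frac12\sum_{L\ge L_0}\cS_L+2C_\delta\NM(E).
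\]
The sum is finite by Lemma~\ref{l:apriori}. Absorb it and let $L_0\to0$.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:beta}}\label{sec:proof}

We keep the setting of Section~\ref{sec:pack}. For $h\le L$ let $Z(h,L)$ be the union of the sets $U(r,r)$ with $r\le h$, and of all the boxes $\tau_{2^kR_1}$, where $k\ge0$ and $\tau$ is a bad chart of size $(h',2^{-Qk}L)$ with $h'\ge2^{-k}h$. By Lemma~\ref{l:vitali} and Theorem~\ref{th:pack},
\begin{equation}\label{eq:Z}
\sum_{h\le L}\frac h{L^2}|Z(h,L)|\lesssim\sum_r\frac{|U(r,r)|}r+\sum_{k\ge0}2^{k(Q+1-2Q)}\sum_L\cS_L\lesssim\NM(E),
\end{equation}
where the first sum is over both $h$ and $L$. The \emph{phase} of a point $y$ is whichever of $E$ and $\G\setminus E$ contains it. We call $y$ \emph{typical} if its phase has density $1$ at $y$. Almost every point is typical.

\begin{lemma}\label{l:dust}
Let $y$ be typical and let $c_0=4^{-Q}/2$.
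\begin{itemize}
\item[(i)] If $r$ is dyadic and the phase of $y$ fills at most a fraction $c_0$ of $B(y,r)$, then $y\in U(r',r')$ for some $r'<r$.
\item[(ii)] Let $(x,\nu,h,L)$ be anchored at $H$ with $t_H(x)=0$. If $y=xe^{t\nu}$ with $h/2\le|t|\le5h$, and $y\in E\sd H$, then $y\in Z(h,L)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $r'<r$ be the largest dyadic radius at which the fraction exceeds $c_0$. A half-space that meets $B(y,r')$ fills at least a fraction $2c_0$ of $B(y,2r')$. So the phase of $y$ is not close to any half-space in $B(y,2r')$, and the round chart of size $(r',r')$ at $y$ is bad.

(ii) Suppose that $y\notin Z(h,L)$. Starting from the given chart, and as long as $2^{-Qk}L\ge h$, we construct charts $\tau^k=(x_k,\nu_k,2^{-k}h,2^{-Qk}L)$ anchored at half-spaces $H_k$, with
\[
t_{H_k}(x_k)=0,\qquad d(x_{k+1},x_k)+h|\nu_{k+1}-\nu_k|\le C_0\eps2^{-k}h .
\]
Indeed, $y\in B(x_k,6h)\subseteq\tau^k_{2^kR_1}$, so $\tau^k$ is clear. Let $H_{k+1}$ be a witness, and move $x_k$ along its normal to a point $x_{k+1}\in\partial H_{k+1}$. Lemma~\ref{l:prop} gives the required properties.

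At the last index we have $h\le2^{-Qk}L<2^Qh$ and $|t_{H_k}(y)-t|\le h/4$. So $B(y,h/4)$ lies on the side of $H_k$ opposite to the phase of $y$. The round ancestor of $\tau^k$ shows that this phase fills at most a fraction $C_0\eps\le c_0$ of the ball. By (i), $y\in Z(h,L)$, a contradiction.
\end{proof}

For a fixed unit vector $\nu$ put $e(x,r)=r^{1-Q}\int_{B(x,r)}|\nu_E-\nu|\,d\mu_E$. If $H$ is a half-space with $|t_H(x)|\le2r$, then
\begin{equation}\label{eq:normal}
|\nu_H-\nu|\le C_0\big(r^{-Q}|(E\sd H)\cap B(x,4r)|+e(x,4r)\big).
\end{equation}
To see this, integrate a cutoff function between $B(x,3r)$ and $B(x,4r)$ against $D\one_H$ and $D\one_E$. The results are $a\nu_H$ with $a\ge r^{Q-1}/C_0$, and $a'\nu+O(r^{Q-1}e(x,4r))$ with $a'\ge0$. They differ by at most $C_0r^{-1}|(E\sd H)\cap B(x,4r)|$.

\begin{prop}\label{p:beta}
Let either $\kappa=\kappa(\G)$ and $G_r=\G$, or $\kappa=\kappa(\nu)$ and $G_r=\{x:e(x,4r)\le\gamma_0\}$, where $\gamma_0=\gamma_0(\G,\nu)>0$ is small. Then
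\[
\sum_{r\text{ dyadic}}\frac1r\int_{G_r}\beta_E(x,r)^{2\kappa}\,dx\lesssim\NM(E).
\]
\end{prop}
\begin{proof}
Take $\mathcal O$ and $R_1$ from Lemma~\ref{l:box}, and choose $\eps$ and $\gamma_0$ small also in terms of $\mathcal O$. Fix a dyadic $r$ and $x\in G_r$. For $k\ge0$ put
\[
h_k=2^{-k}r,\qquad L_k=2^{(\kappa-1)k}r,\qquad a_k=\min\Big\{1,\frac{|Z(h_k,L_k)\cap B(x,4r)|}{h_kr^{Q-1}}\Big\}.
\]
We claim that
\begin{equation}\label{eq:stair}
\beta_E(x,r)\lesssim\sum_{k\ge0}2^{-k}a_k .
\end{equation}
If the round chart of size $(r,r)$ at $x$ is bad, then $a_0\gtrsim1$ and we are done. Otherwise let $H_0$ be a witness for it. If $|t_{H_0}(x)|>2r$, then Lemma~\ref{l:dust}(i) places every typical point of $(E\sd H_0)\cap B(x,r)$ in $Z(r,r)$, and we are done again.

In the remaining case, move $x$ along the normal to $x_0\in\partial H_0$. The round chart $\tau^0$ of size $(r,r)$ at $x_0$ is anchored at $H_0$. Given a clear chart $\tau^k=(x_k,\nu_k,h_k,L_k)$ anchored at $H_k$, let $H_{k+1}$ be a witness, and move $x_k$ along its normal to $x_{k+1}\in\partial H_{k+1}$. By Lemma~\ref{l:prop}, the chart $\tau^{k+1}$ is anchored at $H_{k+1}$. By \eqref{eq:drift},
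\begin{equation}\label{eq:close}
d(x_k,x)\le3r,\qquad|\nu_k-\nu_0|\le C_0\eps,\qquad|t_{H_{k+1}}-t_{H_k}|\le C_0\eps h_k\ \text{ on }B(x,10r).
\end{equation}
Together with \eqref{eq:normal}, this shows that all $\nu_k$ lie in $\mathcal O$.

Let $n$ be the first index for which $\tau^n$ is not clear. Then $\tau^n_{R_1}\subseteq Z(h_n,L_n)$, so $a_n\gtrsim1$ by Lemma~\ref{l:box}. The slab $\{|t_{H_n}|\le h_n\}$ therefore has measure $\lesssim2^{-n}a_nr^Q$ in $B(x,r)$. If there is no such index, put $n=\infty$, $h_n=0$ and $H_n=\lim H_k$.

Let $y\in(E\sd H_n)\cap B(x,r)$ be typical and outside this slab. Choose a finite $k\le n$ with $h_k\le|t_{H_n}(y)|\le4h_k$. By \eqref{eq:close}, $y\in E\sd H_k$, and $y=y'e^{t\nu_k}$ with $y'\in\partial H_k$ and $h_k/2\le|t|\le5h_k$. The chart $(y',\nu_k,h_k,L_k)$ is anchored at $H_k$. For $k=0$ this follows from the choice of $H_0$. For $k\ge1$ it follows from Lemma~\ref{l:prop}, since $y'\in\tau^{k-1}_{R_1}$ by Lemma~\ref{l:box}. Hence $y\in Z(h_k,L_k)$ by Lemma~\ref{l:dust}(ii). The points with a given $k$ also lie in a slab of thickness $8h_k$, so they have measure $\lesssim2^{-k}a_kr^Q$. This proves \eqref{eq:stair}.

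Define $u\geq0$ by $u^{2\kappa}=\sum2^{-2\kappa k}a_k$. Splitting the sum at $2^{-k}=u$ and using $a_k\le1$ gives $\sum2^{-k}a_k\le3u$. Moreover, $\int a_k\,dx\lesssim r|Z(h_k,L_k)|/h_k$ and $2^{-\kappa k}=h_k/L_k$. Therefore
\[
\frac1r\int_{G_r}\beta_E(x,r)^{2\kappa}\,dx\lesssim\sum_k\frac{h_k}{L_k^2}\,|Z(h_k,L_k)| .
\]
The map $(r,k)\mapsto(h_k,L_k)$ is injective, so \eqref{eq:Z} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:beta}]
Since $\beta_E(x,r)\le2^Q\beta_E(x,r')$ for $r\le r'\le2r$, this is the first case of Proposition~\ref{p:beta} combined with Lemma~\ref{l:NM}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main} and \eqref{eq:lusin}]
\emph{Step 1: localization.} Write $B_a=B(x_0,a)$ and $\phi(a)=|(E\sd H)\cap B_a|$. Choose $a\in(r_0,2r_0)$ with $\phi'(a)\le\phi(2r_0)/r_0$, and put $E'=(E\cap B_a)\cup(H\setminus B_a)$. Approximating $\one_{B_a}$ from inside by Lipschitz functions of the distance gives
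\[
D\one_{E'}=D\one_E\llcorner B_a+D\one_H\llcorner(\G\setminus B_a)+\zeta,\qquad|\zeta|(\G)\le\phi'(a).
\]
The measure $|\nu_E-\nu|^2\mu_E=2(|D\one_E|-\langle D\one_E,\nu\rangle)$ is subadditive in $D\one_E$. Replacing $E$ by $E'$, we may thus assume that $|E\sd H|<\infty$ and that $\omega=|\nu_E-\nu|^2\mu_E$ has total mass at most $4\cE$. Put
\[
e^*(x)=\sup_re(x,r),\qquad\beta^*(x)=\sup_r\beta_E(x,r),\qquad f=\min\{1,C_2(e^*+\beta^*)\},
\]
with $C_2$ large. Redefine $f=1$ on the $\mu_E$-negligible set where (P2) fails.

\emph{Step 2: the pointwise inequality.} It is trivial unless $f(x),f(y)<1$. In that case $\gamma=(f(x)+f(y))/C_2$ is small. Let $H_r$ realize $\beta_E(x,4r)$, and put $u(r)=|t_{H_r}(x)|/r$. If $u(r)\le1$, comparing $H_r$ and $H_{r/2}$ in $B(x,2r)$ as in Lemma~\ref{l:half} gives $u(r/2)\ge2u(r)-C_0\gamma$. If $u(r)\ge1$, then one phase fills at most a fraction $C_0\gamma$ of $B(x,r)$, which forces $u(r/2)\ge1$.

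So if $u(r)>C_0\gamma$ for some $r$, then $u(2^{-k}r)\ge1$ for all large $k$, contradicting (P2). Hence $|t_{H_r}(x)|\le C_0\gamma r$ for all $r$, and the same holds at $y$. Take $r=d(x,y)$ and compare, in $B(x,2r)$, the half-spaces chosen at $x$ and at $y$. This gives $|t_{H_r}(y)|\le C_0\gamma r$. Also $|\nu_{H_r}-\nu|\le C_0\gamma$ by \eqref{eq:normal}. Thus $|\langle\bar y-\bar x,\nu\rangle|\le C_0\gamma r$, as required.

\emph{Step 3: the integral.} Test the identity $\mu_E=\langle D\one_E,\nu\rangle+\omega/2$ with a cutoff function, or with the maximum of finitely many. This gives
\begin{equation}\label{eq:content}
\mu_E(B(x,r))\le C_0r^{Q-1}+\omega(B(x,2r)),\qquad\mu_E\Big(\bigcup_iB(x_i,r_i)\Big)\lesssim\sum_ir_i^{Q-1}+\cE .
\end{equation}
By Vitali's lemma and \eqref{eq:content}, the points $x$ with $\omega(B(x,r))>r^{Q-1}$ for some $r$ have $\mu_E$-measure $\lesssim\cE$. At every other point $\mu_E(B(x,r))\le C_0r^{Q-1}$ for all $r$. At such a point, if $e(x,r)>\lambda$, then at least half of the integral comes from the set $\{|\nu_E-\nu|>c\lambda\}$, for a suitable $c>0$. Vitali's lemma and \eqref{eq:content} then yield
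\[
\mu_E\{e^*>\lambda\}\lesssim\cE+\frac1\lambda\int_{\{|\nu_E-\nu|>c\lambda\}}|\nu_E-\nu|\,d\mu_E .
\]
Multiplying by $\lambda^2$ and summing over dyadic $\lambda\le1$, we get $\int\min\{1,e^*\}^2\,d\mu_E\lesssim\cE$.

It remains to bound $\beta^*$ on $P=\{e^*\le2^{-Q}\gamma_0\}$. For each dyadic $r$ take a maximal $r$-separated set $\{x_{r,i}\}$ in $P$, and put $\beta_{r,i}=\beta_E(x_{r,i},2r)$. Every $x\in B(x_{r,i},r)$ lies in $G_{4r}$ and satisfies $\beta_E(x,r)\lesssim\beta_{r,i}\lesssim\beta_E(x,4r)$. By Proposition~\ref{p:beta} and Lemma~\ref{l:NM},
\[
\sum_{r,i}r^{Q-1}\beta_{r,i}^{2\kappa}\lesssim\cE .
\]
The set $P\cap\{\beta^*>\lambda\}$ is covered by the balls $B(x_{r,i},r)$ with $\beta_{r,i}\gtrsim\lambda$. Apply \eqref{eq:content}, multiply by $\lambda^{2\kappa}$ and sum over dyadic $\lambda\le1$. This proves \eqref{eq:main}, and \eqref{eq:lusin} follows by Chebyshev's inequality.
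\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dini}]
Intersecting $E$ with a ball as in Step~1, we may assume that it has finite perimeter. By (P2), the sets $P_j=\{x:\mu_E(B(x,r))\le jr^{Q-1}\text{ for all }r\}$ cover $\mu_E$-almost all of $\G$. Averaging over $B(x,r)$ and using Fubini's theorem,
\[
\int_{P_j}\beta_E(x,r)^{2\kappa(\G)}\,d\mu_E(x)\lesssim\frac jr\int_\G\beta_E(x,2r)^{2\kappa(\G)}\,dx .
\]
Integrate against $dr/r$ and use \eqref{eq:beta}.
\end{proof}

\section{Examples}\label{sec:ex}

The first example proves the optimality statements in Theorems~\ref{th:main} and~\ref{th:beta}.

\begin{prop}
Let $\G$ be a Carnot group, $\nu$ a unit vector, $\kappa=\kappa(\nu)$ and $H=\{\langle\bar x,\nu\rangle>0\}$. For every small $\lambda>0$ there are a smooth set $E$ and a ball $B\supseteq E\sd H$ with $\cE>0$ such that:
\begin{itemize}
\item[(i)] every set $\Gamma$ with the $C(\nu,\lambda)$-cone property satisfies $\mu_E(B\setminus\Gamma)\gtrsim\lambda^{-2\kappa}\cE$;
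\item[(ii)] $\int_0^\infty\int_\G\beta_E(x,r)^p\,dx\,r^{-2}dr\gtrsim\lambda^{p-2\kappa}\cE$ for every $p>0$.
\end{itemize}
The implicit constants do not depend on $\lambda$.
\end{prop}
\begin{proof}
Let $W=\exp\w_\nu$. By the definition of $\kappa$, the layer $\w_\nu\cap\g_\kappa$ is not contained in $[\w_\nu,\w_\nu]$. So there is a nonzero linear form $\xi$ on $\w_\nu$ that vanishes on $[\w_\nu,\w_\nu]$ and on all the other layers. We regard it also as a homomorphism $W\to\R$, and fix $Z\in\w_\nu$ with $\xi(Z)=\pi$. Let $\chi\in C_c^\infty(W\cap B(0,3);[0,1])$ equal $1$ on $W\cap B(0,2)$. For small $a>0$ put $T=a^{-2\kappa}$, $B=B(0,4T)$ and
\[
\varphi(w)=a\,\chi(\delta_{1/T}w)\sin\xi(w),\qquad E=\{we^{t\nu}:w\in W,\ t>\varphi(w)\}.
\]
The defining function $u=t-\varphi(w)$ satisfies $\nu u=1$, and $Yu=-(\Ad_{\exp(t\nu)}Y)\varphi$ for $Y\in\nu^\perp$. Moreover,
\[
\xi(\Ad_{\exp(t\nu)}Y)=\frac{t^{\kappa-1}}{(\kappa-1)!}\,\xi(\ad_\nu^{\kappa-1}Y).
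\]
On $\partial E$ we have $|t|\le a$, so $|Yu|\lesssim a^\kappa+a/T\lesssim a^\kappa$ for unit $Y$. Hence $\mu_E$ is comparable to the image of $dw$ under $\Phi(w)=we^{\varphi(w)\nu}$, and
\[
\cE\lesssim a^{2\kappa}T^{Q-1}+aT^{Q-2}\lesssim a^{2\kappa}T^{Q-1}.
\]

The points $w\in W\cap B(0,T)$ with $|\sin\xi(w)|\ge\frac12$ have measure $\gtrsim T^{Q-1}$. For each of them, $\Phi(w)$ and $\Phi(we^Z)$ are at distance less than $C_3=\|e^Z\|+1$, while their heights differ by at least $a$. If $a=C_3\lambda$, they cannot both lie in $\Gamma$. Since $w\mapsto we^Z$ preserves $dw$, this proves (i).

The functions $\sin(\xi+c)$, $c\in\R$, form a compact family in $L^1(W\cap B(0,1))$, and none of them is an affine function of $\bar w$. So they stay at a positive distance from such functions. It follows that $\beta_E(x,r)\gtrsim a$ whenever $4\le r\le8$ and $x$ is within distance $1$ of $W\cap B(0,T)$. This proves (ii).
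\end{proof}

We end with the question of covering the whole reduced boundary. Let $S_\nu$ be the semigroup generated by $\{e^v:v\in V,\ \langle v,\nu\rangle\ge0\}$. The criterion of \cite[Corollary 5.3]{DLMV} asks that the interior of every $S_\nu$ meet $\exp V$. It fails, for instance, in the free group of rank $2$ and step $3$ \cite{BLD}.

\begin{prop}\label{prop:null}
Suppose that the interior of $S_\nu$ does not meet $\exp V$. Then there is a set $E$ with constant normal $\nu$ such that $\mathcal FE$ is not contained in a countable union of intrinsic Lipschitz graphs of codimension one.
\end{prop}
\begin{proof}
The set $S=\operatorname{int}S_\nu$ is a nonempty dilation-invariant semigroup, and $S=\operatorname{int}\overline{S_\nu}$ by \cite[Lemma 5.5]{DLMV}. Let $O$ be the complement of $\overline{S_\nu}\cup\overline{S_\nu}{}^{-1}$. It is open, symmetric and dilation-invariant. If $\langle v,\nu\rangle>0$, then $e^v$ lies neither in $\operatorname{int}\overline{S_\nu}$ nor in $\overline{S_\nu}{}^{-1}$, so $e^v\in\overline O$. By symmetry and closure, $\exp V\subseteq\overline O$.

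Choose $p_j\in O$ such that every tail of the sequence is dense in $O$, and put $q_j=\delta_{r_j}p_j$. Let $r_j\to0$ so fast that the products $q_1^{i_1}q_2^{i_2}\cdots$, $i_j\in\{0,1\}$, converge uniformly, and that $u^{-1}q_ju'\in O$ whenever $u,u'$ are such products over indices greater than $j$. The products form a Cantor set $K$ with $K^{-1}K\subseteq O\cup\{0\}$.

The open set $E=KS$ satisfies $Ee^v\subseteq E$ whenever $\langle v,\nu\rangle\ge0$. So it has locally finite perimeter and constant normal $\nu$. For $x\in K$ we have $xS\subseteq E$ and $xS^{-1}\cap E=\emptyset$. Hence $K\subseteq\operatorname{spt}\mu_E=\mathcal FE$.

The closure of an intrinsic Lipschitz graph of codimension one has the $C$-cone property for an open cone $C$ that meets $\exp V$. If countably many graphs covered $K$, then by Baire's theorem one of these closures would contain all the products with some fixed initial digits. Its cone would miss $p_j$ for all large $j$. Being open, it would then miss $\overline O\supseteq\exp V$, a contradiction.
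\end{proof}

\end{document}
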